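\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Up}{\mathsf{U}}
\newcommand{\Dn}{\mathsf{D}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Mat}{M}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
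\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}

\title{Polynomial and non-polynomial class counts\\
in parabolic subgroups of general linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Murray reduced conjugacy in a maximal parabolic subgroup of $\GL_n(q)$ to a
family of matrix problems, and showed that their numbers of solutions do not
depend on $q$ when one block has dimension less than 6. We prove that in
general these numbers are as complicated as the numbers of points on arbitrary
schemes of finite type over $\Z$. In particular they need not be polynomials in
$q$, even in a fixed characteristic and on residue classes. The same holds for
the class numbers of general parabolic subgroups and of their unipotent
radicals. This disproves a conjecture of Evseev and answers a question of
Goodwin and R\"ohrle. In the other direction, using a computation of Pak and
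Soffer, we show that the class number of a maximal parabolic subgroup is an
integral polynomial in $q$ when one block has dimension at most 12.
\end{abstract}

\section{Introduction}
The number of conjugacy classes of $\GL_n(q)$ is a polynomial in $q$. It is an
old problem whether the subgroups attached to flags share this property. For the
unitriangular group this is Higman's conjecture \cite{Hi}, which Pak and Soffer
\cite{PS} verified for $n\le16$. Halasi and P\'alfy \cite{HP} showed that
polynomiality fails for some pattern groups, where one is free to prescribe a
partial order of nonzero entries. It is hard to transfer such examples to
parabolic subgroups, because a non-polynomial term in a class number might be
cancelled by other terms.

Murray \cite{Mu} proved that the class number of a maximal parabolic subgroup is
a polynomial when one block has dimension at most 5, and Evseev
\cite[Proposition~1.4]{Ev} raised this bound to 6. Evseev also conjectured that
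the number of unipotent classes in every parabolic subgroup is a polynomial
\cite[Conjecture~1]{Ev}. Goodwin and R\"ohrle \cite[Question~1.1]{GR} asked
whether the class number of the unipotent radical is always a polynomial, and
proved that it is when there are at most five blocks. Mozgovoy \cite{Mo} and
Hennecart and Perry \cite{HeP} conjectured extensions to all acyclic quivers.

The maximal parabolic subgroup
\[
P^{(m,n)}=\begin{pmatrix}\GL_m(k)&\Mat_{m,n}(k)\\0&\GL_n(k)\end{pmatrix}
\]
is the semidirect product of
\[
U=\begin{pmatrix}I_m&\Mat_{m,n}(k)\\0&I_n\end{pmatrix}
\quad\text{and}\quad
L=\begin{pmatrix}\GL_m(k)&0\\0&\GL_n(k)\end{pmatrix}.
\]
For $h\in L$, the classes meeting $Uh$ correspond to the orbits of $C_L(h)$ on
$U/[U,h]$. When $h$ is unipotent, with Jordan types $\mu$ and $\nu$ in its two
blocks, finding these orbits is the matrix problem $k[x]_{\mu\times\nu}$ of
\cite{Mu}. Let $\kappa_{\mu\nu}(q)$ be the number of orbits for $k=\F_q$.
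Murray's main theorem shows that $\kappa_{\mu\nu}$ is constant if $m<6$ or $n<6$.

Our main result, Theorem~\ref{T-univ}, determines how badly this fails in
general. The number of $\F_q$-points of \emph{any} scheme of finite type over
$\Z$ can be obtained from finitely many of the $\kappa_{\mu\nu}$ by rational
operations and substitutions $q\mapsto q^d$. It can also be obtained in this way
from class numbers of parabolic subgroups, or from class numbers of their
unipotent radicals. So the question of Goodwin and R\"ohrle has a negative
answer, and the conjectures in the second paragraph above are false.

As in the work of Belkale and Brosnan on graph hypersurfaces \cite{BB}, we avoid
the problem of cancellation by studying all the counts together and extracting
matroid counts from them. Sections~\ref{S-flags} and~\ref{S-pairs} pass from the
matrix problem to descending chains of submodules of $k[[x,y]]^3$.
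Sections~\ref{S-latt} to~\ref{S-walks} show that chains with suitable dimensions
encode walks that go both down and up. Section~\ref{S-conf} uses these walks to
count configurations in the projective plane, and Section~\ref{S-large}
completes the proof.

Finally, in Section~\ref{S-small} we show that the class number of $P^{(m,n)}$
is an integral polynomial in $q$ if $m\le12$ or $n\le12$. This covers all
maximal parabolic subgroups in dimension at most 25. It is the only result here
that relies on a machine computation, which we quote from \cite{PS}.

We do not decide whether the \emph{total} class number of $P^{(m,n)}$ is a
polynomial for all $m$ and $n$. By our results this would require cancellation
between different matrix problems. By \cite[Theorem~1.2]{Ev} it would imply
Higman's conjecture, which we also leave open.

\section{Notation}\label{S-nota}
The field $k$ has $q$ elements, and all dimensions and colengths are taken over
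$k$. We put $[n]=(q^n-1)/(q-1)$ and write $\cl(G)$ for the class number of a
finite group $G$. For $l=(l_1,\dots,l_s)$, a \emph{flag of type $l$} is a chain
$0=V_0\subseteq\dots\subseteq V_s=V$ with $\dim V_i/V_{i-1}=l_i$. Its dimension
is $|l|=\sum l_i$. The stabilizer of such a flag of vector spaces is $P^l$, and
$U^l$ is its unipotent radical. For a partition $\lambda$ we put
$M_\lambda=\bigoplus_i k[[x]]/(x^{\lambda_i})$.

Let $\cF$ be the ring of functions from prime powers to $\Q$, two functions
being identified if they differ at finitely many places. It contains the field
$\Q(q)$. A subring $\cR\subseteq\cF$ is \emph{closed} if
\begin{enumerate}
\item it contains $\Q(q)$;
\item with $f(q)$ it contains $f(q^d)$ for every $d\ge1$; and
\item with $f$ it contains $1/f$, whenever $f$ has only finitely many zeros.
\end{enumerate}
For example, $\Q(q)$ is closed. From now on $\cR$ denotes a closed subring.

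\section{The matrix problem and flags}\label{S-flags}
In this section, modules are finite dimensional $k[[x]]$-modules. Let $\rho_l$
be the number of isomorphism classes of flags of modules of type $l$. This is
the number of unipotent classes in $P^l$. We express it in terms of the
$\kappa_{\mu\nu}$.

The trace form identifies the dual of $U/[U,h]$ with $\Hom(M_\mu,M_\nu)$. A
finite group has equally many orbits on a finite vector space and on its dual,
because each element fixes equally many vectors in both (compare
\cite[Section~5]{Ev}). After transposing, we find that $\kappa_{\mu\nu}$ is the
number of orbits of $\Aut M_\mu\times\Aut M_\nu$ on $\Hom(M_\nu,M_\mu)$. The
action of the second factor is described by a standard argument with the
Auslander algebra.

\begin{lemma}\label{L-chains}
Suppose $\nu$ has $n_r$ parts equal to $r$, and let $M$ be a module. Putting
$W_r=f(\ker x^r)$ gives a bijection from the $\Aut M_\nu$-orbits of maps
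$f\colon M_\nu\to M$ to the chains of subspaces
$0=W_0\subseteq W_1\subseteq\cdots$ of $M$ such that
\begin{equation}\label{E-chain}
xW_r\subseteq W_{r-1}\quad\text{and}\quad
\dim W_r/(W_{r-1}+xW_{r+1})\le n_r\qquad(r\ge1).
\end{equation}
\end{lemma}

\begin{proof}
First note that if $n_r=0$ for $a<r\le b$, then induction on $r$ in
\eqref{E-chain} gives
\begin{equation}\label{E-gap}
W_r/W_a=x(W_{r+1}/W_a)\qquad(a<r\le b).
\end{equation}
As $x$ is nilpotent, the chain is therefore constant from $r=\nu_1$ on.

Take $s\ge\max(\nu_1,\dim M)$, and put $G=M_{(s,\dots,2,1)}$ and
$\Gamma=\End G$. The functor $\Hom(G,-)$ to $\Gamma$-modules is fully faithful
on modules killed by $x^s$, and it takes them to projectives. The algebra
$\Gamma$ is generated by its $s$ obvious idempotents and the natural maps
between consecutive summands of $G$, and these maps generate its radical. On
$\Hom(G,M)=\bigoplus_{r\le s}\ker x^r$ they act by inclusion and by
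multiplication by $x$. So the submodules of $\Hom(G,M)$ are the chains $W$ with
$xW_r\subseteq W_{r-1}$, and the $r$th simple module has multiplicity
$\dim W_r/(W_{r-1}+xW_{r+1})$ in the head of $W$. Its multiplicity in the head
of the projective $\Hom(G,M_\nu)$ is $n_r$. By the theory of projective covers,
this projective maps onto $W$ exactly when \eqref{E-chain} holds, and any two
such surjections differ by an automorphism.
\end{proof}

\begin{proposition}\label{P-rho}
Each $\rho_l$ is a $\Z$-linear combination of the functions $\kappa_{\mu\nu}$
with $|\mu|=|l|$.
\end{proposition}

\begin{proof}
Put $m=|l|$. It is enough to count flags whose subquotients have given types
$\lambda^1,\dots,\lambda^s$, with $|\lambda^i|=l_i>0$. Let $B_i$ be the list of
multiplicities of $1,2,\dots,\lambda^i_1$ in $\lambda^i$, and let
$A=(0,\dots,0,m)$ with $m$ zeros. For positive integers $j_1,\dots,j_{s+1}$,
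choose $\nu$ so that $(n_1,n_2,\dots)$ is the concatenation
\[
A^{j_1}B_1\,A^{j_2}B_2\cdots A^{j_s}B_s\,A^{j_{s+1}-1},
\]
followed by zeros. By Lemma~\ref{L-chains}, $\sum_{|\mu|=m}\kappa_{\mu\nu}$
counts isomorphism classes of $m$-dimensional modules with a chain
\eqref{E-chain}.

Suppose a copy of $A$ occupies positions $a+1,\dots,a+m+1$. By \eqref{E-gap},
this part of the chain is the $x$-adic filtration of $W_{a+m+1}/W_a$. In
particular $W_{a+1}=W_a$. The inequality at position $a+m+1$ is vacuous. So the
conditions in different segments are independent, and a copy of $A$ contributes
one unrestricted subquotient. The quotient $M/\bigcup W_r$ is also unrestricted.
The segment $B_i$ contributes a subquotient with an exhaustive chain satisfying
\eqref{E-chain} for $\lambda^i$.

Now delete those unrestricted subquotients which are zero. This gives
\[
\sum_{|\mu|=m}\kappa_{\mu\nu}
=\sum_{0\le c_1,\dots,c_{s+1}\le m}
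\binom{j_1}{c_1}\cdots\binom{j_{s+1}}{c_{s+1}}N_c,
\]
where $N_c$ counts the structures with $c_i$ nonzero unrestricted subquotients
in the $i$th gap. The right side is a polynomial of degree at most $m$ in each
$j_i$. Its value $N_0$ at the origin is thus a fixed integral combination of its
values for $1\le j_i\le m+1$.

In a structure counted by $N_0$, the $i$th subquotient is a quotient of
$M_{\lambda^i}$, by Lemma~\ref{L-chains}. The dimensions add up to $m$, so it is
isomorphic to $M_{\lambda^i}$ and its chain is $(\ker x^r)$. Hence $N_0$ is the
required number.
\end{proof}

\section{Commuting pairs}\label{S-pairs}
Let $R=k[[x,y]]$, with maximal ideal $\m$, and let $g(V)=\dim V/\m V$ be the
number of generators of an $R$-module $V$. Let $h_l$ be the sum of $1/|\Aut|$
over isomorphism classes of flags of $R$-modules of type $l$. Let $e_l$ be the
same sum over flags with semisimple subquotients. A finite group $G$ has
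$|G|\cl(G)$ commuting pairs, so
\begin{equation}\label{E-e}
e_l=\frac{|U^l|\cl(U^l)}{|P^l|}=\frac{\cl(U^l)}{\prod_i|\GL_{l_i}(k)|}.
\end{equation}

The number $\cl(P^l)$ counts isomorphism classes of flags of
$k[x^{\pm1}]$-modules. By counting commuting pairs, it is also the sum of
$1/|\Aut|$ over flags of $k[x^{\pm1},y^{\pm1}]$-modules. Decompose these modules
according to their supports, as in \cite{Ev,Mo}. With $l$ running over
$s$-tuples of nonnegative integers, we obtain
\begin{equation}\label{E-euler}
\sum_l\cl(P^l)u^l
=\prod_{d\ge1}\Bigl(\sum_l\rho_l(q^d)u^{dl}\Bigr)^{a_d}
=\prod_{d\ge1}\Bigl(\sum_l h_l(q^d)u^{dl}\Bigr)^{b_d}.
\end{equation}
Here $a_d,b_d\in\Q[q]$ count the closed points of degree $d$ on the split tori
of dimensions 1 and 2.

The M\"obius function of a submodule lattice is $(-1)^cq^{\binom c2}$ on a
semisimple interval of dimension $c$, and zero on other intervals. So for every
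nonzero finite $R$-module $V$,
\begin{equation}\label{E-mob}
\sum_{\m V\subseteq V'\subseteq V}(-1)^cq^{\binom c2}=0,
\qquad c=\dim V/V'.
\end{equation}
Apply this repeatedly to the subquotients of a flag. It shows that each $h_l$ is
a $\Z[q^{\pm1}]$-linear combination of the $e_{l'}$ with $|l'|=|l|$, and
conversely.

Finally, let $f_l$ be the number of chains of submodules
\begin{equation}\label{E-framed}
R^3=K_0\supseteq K_1\supseteq\dots\supseteq K_s,\qquad
\m K_{i-1}\subseteq K_i,\qquad \dim K_{i-1}/K_i=l_i.
\end{equation}

\begin{proposition}\label{P-framed}
Suppose $\cR$ contains all $\kappa_{\mu\nu}$, or all $\rho_l$, or all
$\cl(P^l)$, or all $\cl(U^l)$. Then $\cR$ contains all $f_l$.
\end{proposition}

\begin{proof}
The first hypothesis implies the second by Proposition~\ref{P-rho}, and the
second implies the third by \eqref{E-euler}. The coefficient of $u^l$ on the
right of \eqref{E-euler} is $(q-1)^2h_l$ plus a polynomial in $q$ and the
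$h_{l'}(q^d)$ with $|l'|<|l|$. So under the third hypothesis every $h_l$ lies in
$\cR$, by induction. In all four cases, then, every $e_l$ lies in $\cR$.

Let $e_{l,t}$ be the part of $e_l$ coming from modules with $t$ generators. To
append a block of size $r$ to a commuting pair $(X,Y)$, we choose $r$ pairs of
columns $(a,b)$ with $Xb=Ya$. Each pair can be chosen in $q^{|l|+t}$ ways, so
\[
|\GL_r(k)|\,e_{(l,r)}=\sum_t q^{rt}e_{l,t}.
\]
As $r$ varies this is a Vandermonde system, whence $e_{l,t}\in\cR$. A module of
dimension $|l|$ with $t$ generators admits
$q^{3|l|}\prod_{i=0}^{t-1}(1-q^{i-3})$ surjections from $R^3$. The sum of the
$e_{l,t}$ with these weights is $f_{(l_s,\dots,l_1)}$.
\end{proof}

\section{Lattices}\label{S-latt}
A \emph{lattice} is a submodule $K\subseteq R^3$ of finite colength. We write
$K:\m=\{v\in R^3:\m v\subseteq K\}$. A minimal free resolution of $K$ has the
form $0\to R^{g(K)-3}\to R^{g(K)}\to K\to0$, and $\Tor_1(K,k)=\Tor_2(R^3/K,k)$
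is the socle of $R^3/K$. Therefore
\begin{equation}\label{E-soc}
g(K)=3+\dim(K:\m)/K.
\end{equation}

If $K'\subset K$ has colength one, we call $K'$ a \emph{lower neighbour} of $K$,
and $K$ an \emph{upper neighbour} of $K'$. In this situation the definition of
$g$ and \eqref{E-soc} give
\begin{equation}\label{E-step}
g(K')-g(K)=-1+\dim\m K/\m K'=1-\dim(K:\m)/(K':\m).
\end{equation}
In particular $g$ changes by at most one. If $K=K'+kv$, the first dimension in
\eqref{E-step} is that of the span of $xv$ and $yv$ in $K'/\m K'$. We call it
the \emph{rank} of $v$. If $K'$ is the kernel of a linear form $\varphi$ on
$K/\m K$, the second dimension is that of the span of the forms
$w\mapsto\varphi(xw)$ and $w\mapsto\varphi(yw)$ on $(K:\m)/K$. We call it the
\emph{rank} of $\varphi$. For both kinds of neighbour, passing to the neighbour
changes $g$ by one minus the rank.

\begin{lemma}\label{L-extreme}
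If $g(K)\ge3(d+1)$, then $K$ has colength at least $3\binom{d+1}2$. Equality
holds only for $K=\m^dR^3$.
\end{lemma}

\begin{proof}
Put $K^{(j)}=K:\m^j$. The quotient $K^{(j+1)}/K^{(j)}$ is semisimple of
dimension $g(K^{(j)})-3$, so $g(K^{(j+1)})\ge g(K^{(j)})-3$. The first $d$
quotients thus have dimensions at least $3d,3(d-1),\dots,3$. If the colength
equals their sum $3\binom{d+1}2$, then $K^{(d)}=R^3$. So $K$ contains
$\m^dR^3$, which has the same colength.
\end{proof}

\section{The blow-up}\label{S-blow}
We now describe the neighbours of certain lattices geometrically. These lattices
are contracted in the sense of Zariski; see \cite{Ko} for the theory of
contracted modules. We prove what we need directly.

Let $X\to\Spec R$ be the blow-up of $\m$, with exceptional curve
$E\cong\mathbb P^1$. The line bundle $\cO(1)=\m\cO_X=\cO_X(-E)$ is generated by
$x$ and $y$, and $H^0(\cO(d))=\m^d$ for $d\ge0$. By a \emph{sheaf} we mean a
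coherent subsheaf $\cK\subseteq\cO_X^3$ of finite colength. Neighbours of
sheaves are defined as for lattices. The completed local ring at a point
$p\in E(k)$ is isomorphic to $R$, so the stalk $\cK_p$ can be treated as a
lattice. Let $g_p$ be its number of generators. Each sheaf gives lattices
\[
K_d(\cK)=H^0(X,\cK(d))\subseteq\m^dR^3 .
\]

The restriction $\cK|_E$ has rank 3 and degree 0. It is the direct sum of a
torsion part and a copy of its image $\overline\cK$ in $\cO_E^3$, which is a sum
of line bundles. For $d\ge1$, call $\cK$ \emph{$d$-regular} if no summand of
$\overline\cK(d)$ has negative degree. In that case let
\[
z=\dim\Hom(\overline\cK(d),\cO_E)
\]
be the number of summands of degree 0. A sheaf of colength less than $d$ is
$d$-regular with $z=0$.

\begin{lemma}\label{L-dict}
Let $\cK$ be $d$-regular, and write $K_j=K_j(\cK)$.
\begin{enumerate}
\item[(a)] We have $\m K_d=K_{d+1}$, $K_d:\m=K_{d-1}$ and $g(K_d)=3(d+1)$. The
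lattice $K_d$ determines $\cK$ among $d$-regular sheaves, and every sheaf
containing $\cK$ is $d$-regular.
\item[(b)] The neighbours of $K_d$ with $3(d+1)$ generators are exactly the
$K_d(\cK')$ with $\cK'$ a $d$-regular neighbour of $\cK$. If $z=0$, no neighbour
has more generators.
\item[(c)] The number of lower neighbours of $K_d$ with fewer generators is
\[
\frac1{q-1}\Bigl(q^{3(d+1)}-\sum_{p\in E(k)}q^{g_p}+q^{z+1}\Bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We use the exact sequences
\[
0\to\cK(j+1)\to\cK(j)\to\cK|_E(j)\to0,\qquad
0\to\cK(j-1)\to\cK(j)^2\xrightarrow{(x,y)}\cK(j+1)\to0 .
\]
Regularity says that $H^1(\cK|_E(j))=0$ for $j\ge d-1$. By Serre vanishing and
descending induction, $H^1(\cK(j))=0$ for $j\ge d-1$. Conversely
$H^1(\cK(d-1))=0$ implies regularity, since $H^2$ vanishes on $X$. This
condition passes to larger sheaves.

The second sequence now gives $K_{j+1}=\m K_j$ for $j\ge d$. So $K_d$ determines
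$K_j$ for large $j$, and hence $\cK$. The equality $K_d:\m=K_{d-1}$ holds
because $x$ and $y$ generate $\cO(1)$. With $\cQ=\cK|_E(d)$, the first sequence
gives
\[
(K_d:\m)/K_d=H^0(\cQ(-1)),\qquad K_d/\m K_d=H^0(\cQ).
\]
The last space has dimension $3(d+1)$ by Riemann--Roch.

(b) If $\cK'$ is a $d$-regular neighbour, then $K_d(\cK')$ is a neighbour of
$K_d$ because $H^1$ vanishes, and it has $3(d+1)$ generators by (a). We prove
the converse.

An upper neighbour of $K_d$ is given by a nonzero $v\in H^0(\cQ(-1))$, and $v$
cannot have rank 0. If it has rank 1, it is killed by a nonzero linear form. It
then spans a subsheaf of length one in $\cQ(-1)=\cK(d-1)/\cK(d)$. Write the
preimage of this subsheaf as $\cK'(d)$. Then $\cK'$ agrees with $\cK$ away from
one point, so $\cK'\subseteq\cO_X^3$ because $X$ is a normal surface. It is
$d$-regular by (a), and $K_d(\cK')=K_d+kv$.

A lower neighbour is given by a nonzero linear form $\varphi$ on $H^0(\cQ)$. If
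$\ell_p\in kx+ky$ defines the point $p$, the cokernel of
$\ell_p\colon H^0(\cQ(-1))\to H^0(\cQ)$ is the fibre $\cQ\otimes k(p)$. So the
forms of rank at most 1 make up the union of the $q+1$ subspaces
$(\cQ\otimes k(p))^*$, of dimensions $g_p$. Any two of these meet in the space
of forms of rank 0. That space is dual to the cokernel of
$H^0(\cQ(-1))^2\to H^0(\cQ)$, so it has dimension $z$.

A form of rank 1 therefore defines a lower neighbour $\cK'$ of $\cK$ at a point
$p$, with $K_d(\cK')=\ker\varphi$. Since the rank is not 0, the map
$H^0(\cK(d-1))\to k(p)$ is onto. Hence $H^1(\cK'(d-1))=0$, and $\cK'$ is
$d$-regular. If $z=0$, no nonzero form has rank 0.

(c) The union above has $q^z+\sum_p(q^{g_p}-q^z)$ elements, and all other forms
have rank 2.
\end{proof}

\section{Closed walks}\label{S-walks}
Let $w$ be a word in the letters $\Dn$ and $\Up$. Let $c_w$ be the number of
walks through lattices from $R^3$ back to $R^3$ which move to a lower neighbour
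at each $\Dn$ and to an upper neighbour at each $\Up$. The chains
\eqref{E-framed} only descend, but they can imitate these walks. The reason is
that multiplication by $\m$ makes a lattice $K_d(\cK)$ smaller without changing
its sheaf.

\begin{proposition}\label{P-walks}
If $\cR$ contains all $f_l$, then it contains all $c_w$.
\end{proposition}

\begin{proof}
We may assume that $w$ is nonempty and has equally many of each letter. Take $d$
greater than the length of $w$, and begin $l$ with $(3,6,\dots,3d)$. This forces
a chain \eqref{E-framed} to begin with $R^3,\m R^3,\dots,\m^dR^3=K_d(\cO_X^3)$.
Now read $w$, and append two entries to $l$ for each letter. Suppose the chain
has reached $K_j(\cK)$, where $j\ge d$ and $\cK$ has colength less than $d$.

For $\Dn$, append $(1,\,3(j+1))$. The first step goes to a lower neighbour $K'$.
The second is possible only if $g(K')\ge3(j+1)$. By Lemma~\ref{L-dict}, this
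means that $K'=K_j(\cK')$ for a lower neighbour $\cK'$ of $\cK$. The second step
must then go to $\m K'=K_{j+1}(\cK')$.

For $\Up$, append $(3(j+1)-1,\,3(j+2))$. The first step goes to an upper
neighbour $K'$ of $\m K_j(\cK)=K_{j+1}(\cK)$. Every such neighbour is allowed,
since $K_{j+1}(\cK):\m=K_j(\cK)$. The second step is possible exactly when
$K'=K_{j+1}(\cK')$ for an upper neighbour $\cK'$ of $\cK$, and it must go to
$K_{j+2}(\cK')$.

All the sheaves which occur have colength less than $d$, so regularity is no
restriction. Thus $f_l$ counts the walks of shape $w$ through sheaves from
$\cO_X^3$ back to itself. Each step changes the stalk at one of the $q+1$ points
of $E(k)$, and different stalks are independent. Hence
\[
f_l=\sum_\pi (q+1)q\cdots(q+2-|\pi|)\prod_{J\in\pi}c_{w|J},
\]
where $\pi$ runs over the set partitions of the positions of $w$, and $w|J$ is
the subword on $J$. The partition with one part contributes $(q+1)c_w$. The
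others involve only shorter words, so the result follows by induction.
\end{proof}

\section{Configurations in the plane}\label{S-conf}
The \emph{rank function} of a tuple $(\lambda_1,\dots,\lambda_s)$ of vectors
takes a set $J$ of indices to the dimension of the span of the $\lambda_j$ with
$j\in J$. In this section we prove the following.

\begin{proposition}\label{P-conf}
Suppose $\cR$ contains all $c_w$. Then it contains the number of $s$-tuples of
nonzero linear forms on $k^3$ with any given rank function.
\end{proposition}

We shall build sheaves which store one point of the projective plane in each of
$e$ stalks. We then find operators which measure the configuration of these
points while leaving the sheaf unchanged.

\subsection*{Operators}
Take the lattices as an orthonormal basis of a vector space over $\Q$. As in the
theory of differential posets \cite{St}, let $\Dn$ and $\Up$ send a lattice to
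the sum of its lower and of its upper neighbours. They are adjoint to each
other. Let $\cA$ consist of the $\Q(q)$-linear combinations of words in $\Dn$
and $\Up$. Each $a\in\cA$ acts for all but finitely many $q$, and our hypothesis
says that $\langle aR^3,R^3\rangle\in\cR$.

Each construction below involves only lattices of colength bounded independently
of $q$. Suppose that $a\in\cA$ is diagonal on a set of these, and that its
eigenvalues are the values at $q$ of a fixed finite list of rational functions.
Distinct members of the list take distinct values for large $q$. By Lagrange
interpolation, a polynomial in $a$ then realizes any assignment of elements of
$\Q(q)$ to the members of the list.

Two distinct lattices have a common lower neighbour exactly when they have a
common upper neighbour, these being their intersection and their sum. By
\eqref{E-soc}, then,
\[
(\Up\Dn-\Dn\Up)K=([g(K)]-[g(K)-3])K=q^{g(K)-3}[3]\,K .
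\]
So $\cA$ supplies the projections onto each value of $g$. It therefore supplies
the parts $\Dn_\epsilon$ and $\Up_\epsilon$ of $\Dn$ and $\Up$ which change $g$
by $\epsilon$.

Fix $e\ge1$, put $d=3e$, and identify each $d$-regular sheaf $\cK$ with
$K_d(\cK)$. By Lemma~\ref{L-dict}(b), $\Dn_0$ and $\Up_0$ send a $d$-regular
sheaf to the sum of its $d$-regular lower and upper neighbours, respectively.

The operator $\Up_1\Dn_{-1}$ is diagonal on these sheaves. Indeed, by
\eqref{E-step} neither of its steps changes $\m K$, so it can only take $K$ to a
lattice of the same colength inside $\m K:\m=K$. Its eigenvalue is given by
Lemma~\ref{L-dict}(c), and is a fixed nonconstant affine function of
\[
\sum_{p:\,g_p>3}(q^{g_p}-q^3)-q^{z+1}.
\]
Call the multiset of those $g_p$ which are at least 5 the \emph{profile} of
$\cK$. Since $z\le3$, the displayed polynomial determines the profile. Among
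sheaves with no $g_p$ equal to 4, it also determines $z$. So elements of $\cA$
can select a given profile and, on sheaves with no $g_p$ equal to 4, multiply by
any function of $z$.

\subsection*{Stalks}
Let $p\in E(k)$. Write its completed local ring as $O=k[[\xi,\eta]]$, with
maximal ideal $\n$ and with $E$ defined by $\eta$. Let $S_j$ be the space of
forms of degree $j$ in $S=k[\xi,\eta]$. Put
\[
A=\n^3O^3,\qquad A_h=A+S_1h\quad(0\ne h\in S_1^3).
\]
The lattice $A$ has colength 18 and has 12 generators. The lattice $A_h$ has 11
generators, since $A_h/\n A_h=S_1h\oplus S_3^3/S_2h$. By \eqref{E-soc},
\begin{equation}\label{E-colon}
A_h:\n=\n^2O^3+kh,\qquad\text{and so}\qquad \n(A_h:\n)=A_h .
\end{equation}

\begin{lemma}\label{L-stalk}
\begin{enumerate}
\item[(a)] The upper neighbours of $A$ are the $A+ku$ with $0\ne u\in S_2^3$.
They have 11 generators. The upper neighbours of $A+ku$ with 11 generators are
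the $A_h$ with $u\in S_1h$.
\item[(b)] Every upper neighbour of $A_h$ has 10 generators, except that if
$h=\ell c$ with $\ell\in S_1$ and $c\in k^3$, then $A+S_2c$ has 11.
\item[(c)] If $B$ is an upper neighbour of $A_h$ with 10 generators, then $A_h$
is the only lower neighbour of $B$ with 11 generators.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Both $A:\n$ and $(A+ku):\n$ equal $\n^2O^3$, and $u$ has rank 2 over $A$. A
vector $v\in S_2^3\setminus ku$ has rank less than 2 over $A+ku$ exactly when
$\ell v=\ell'u$ for some $\ell,\ell'\in S_1$ with $\ell\ne0$. These two forms
are then independent, so $u=\ell h$ and $v=\ell'h$ for some $h\in S_1^3$.

(b) By \eqref{E-colon}, a neighbour is given by $\alpha h+v$ with $\alpha\in k$
and $v\in S_2^3$. This vector has rank 2 unless $\alpha=0$ and $v$ is killed by
a nonzero linear form in $S^3/Sh$. That module is torsion-free unless
$h=\ell c$. In the latter case its torsion in degree 2 is the line $S_2c/S_1h$.

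(c) By \eqref{E-step}, any such lower neighbour $B'$ has
$B':\n=B:\n=A_h:\n$. So it contains $A_h$ by \eqref{E-colon}.
\end{proof}

\subsection*{Storing a configuration}
A \emph{marked sheaf} has stalks $A_{\eta c_p}$, with $0\ne c_p\in k^3$, at $e$
points $p\in E(k)$, and equals $\cO_X^3$ elsewhere. It is determined by the $e$
points and the lines $kc_p$, and these can be chosen freely. For such a sheaf
$\overline\cK=\cO_E(-3\sum p)^3$, so it is $d$-regular with $z=3$.

\begin{lemma}\label{L-store}
Some element of $\cA$ takes $R^3$ to a positive multiple $\Omega$ of the sum of
all marked sheaves.
\end{lemma}

\begin{proof}
We apply four operators in turn.
\begin{enumerate}
\item Apply $\Dn$ a total of $3\binom{d+1}2$ times and select $g=3(d+1)$. By
Lemma~\ref{L-extreme} we get a positive multiple of $\m^dR^3$, that is, of the
sheaf $\cO_X^3$.

\item Apply $\Dn_0^{18e}$ and select the profile $(12^e)$. By
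Lemma~\ref{L-extreme}, a surviving sheaf has stalk $A$ at $e$ points and equals
$\cO_X^3$ elsewhere. Every such sheaf is $d$-regular, and so are all sheaves
containing it. So all of them occur with the same positive coefficient.

\item Apply $\Up_0$ a total of $e$ times, requiring each step to replace a 12 in
the profile by an 11. The $e$ stalks are now of the form $A+ku$.

\item Apply $\Up_0$ a total of $e$ times, requiring each step to preserve the
profile. Then select $z=3$.
\end{enumerate}
The last condition says that each of the $e$ stalks still has image
$\xi^3k[[\xi]]^3$ modulo $\eta$. By Lemma~\ref{L-stalk}, a stalk changed twice
in the fourth stage contains some $S_2c$, which violates this. So each stalk is
changed exactly once, and becomes $A_h$ with $h$ divisible by $\eta$. Thus only
marked sheaves survive. Each is reached in the last two stages in
$(e!)^2(q+1)^e$ ways, since $ku$ can be any line in $S_1h$.
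\end{proof}

\subsection*{Measuring a configuration}
For a marked sheaf, let $n_i$ be the number of nonzero linear forms on $k^3$
which vanish on exactly $i$ of the $e$ vectors $c_p$.

\begin{lemma}\label{L-measure}
For each $i$, some element of $\cA$ multiplies every marked sheaf by its $n_i$.
\end{lemma}

\begin{proof}
For $0\le j\le e$ define $\Theta_j\in\cA$ as follows. Apply $\Up_0$ a total of
$j$ times, each time replacing an 11 in the profile by a 10. Multiply by $q^z$.
Then apply $\Dn_0$ a total of $j$ times, each time replacing a 10 by an 11.
Finally divide by $(j!)^2$. By Lemma~\ref{L-stalk}(c), the downward steps return
a marked sheaf $\cK$ to itself. So $\Theta_j$ multiplies $\cK$ by
$\sum q^{z(\cK')}$, where $\cK'$ runs over the sheaves obtained by replacing $j$
of the $e$ stalks by upper neighbours with 10 generators.

The upper neighbours of the stalk at $p$ are the lines $kv$ in the
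8-dimensional space $(A_{\eta c_p}:\n)/A_{\eta c_p}$. The congruence
$v\equiv\xi^2\bar v$ modulo $(\eta,\xi^3)$ defines a linear map
$v\mapsto\bar v$ from this space onto $k^3$. By Lemma~\ref{L-stalk}(b), exactly
one line is excluded, and on that line $\bar v$ spans $kc_p$.

We have $\overline\cK(d)\cong\cO_E^3$. The sheaf $\overline{\cK'}(d)$ is
obtained from it by allowing, at each changed point, a simple pole with residue
in $k\bar v$. A map from $\overline{\cK'}(d)$ to $\cO_E$ is therefore the same
as a linear form $\lambda$ on $k^3$ which kills all the chosen $\bar v$. So
$q^{z(\cK')}$ is the number of these forms.

Now fix $\lambda$ and count the admissible lines at $p$ with
$\lambda(\bar v)=0$. If $\lambda=0$ there are $[8]-1$. Otherwise there are
$[7]-1$ if $\lambda(c_p)=0$, and $[7]$ if not. Hence $\sum_j\Theta_jT^j$
multiplies $\cK$ by
\[
\bigl(1+([8]-1)T\bigr)^e
+\sum_{i=0}^e n_i\bigl(1+([7]-1)T\bigr)^i\bigl(1+[7]T\bigr)^{e-i}.
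\]
The $e+1$ polynomials in $T$ which appear in the sum are linearly independent
over $\Q(q)$, so we can solve for the $n_i$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P-conf}]
Let $t_1,\dots,t_s\in\Q$. By Lemma~\ref{L-measure}, some $a\in\cA$ multiplies
each marked sheaf by $\prod_{j=1}^s\sum_i n_i(1+t_j)^i$. Expand this as a sum
over tuples $(\lambda_1,\dots,\lambda_s)$ of nonzero linear forms. For a fixed
tuple with rank function $r$, the sum over each line $kc_p$ contributes the
factor
\[
W_r=\sum_{kc\subset k^3}\ \prod_{j:\,\lambda_j(c)=0}(1+t_j)
=\sum_{J\subseteq\{1,\dots,s\}}[3-r(J)]\prod_{j\in J}t_j .
\]
Let $N_r$ be the number of tuples with rank function $r$. We obtain
\[
\sum_r N_rW_r^{\,e}
=[3]^e\,\frac{\langle a\Omega,\Omega\rangle}{\langle\Omega,\Omega\rangle}.
\]
Both inner products lie in $\cR$, by Lemma~\ref{L-store} and because $\cA$ is
closed under adjoints. The denominator is nonzero for large $q$. So the left
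side lies in $\cR$ for every $e\ge1$.

The $W_r$ are distinct nonzero polynomials in $q$ and the $t_j$. Choose the
$t_j$ so that they remain distinct and nonzero in $\Q(q)$. Letting $e$ vary, we
get a Vandermonde system for the $N_r$. Hence each $N_r$ lies in $\cR$.
\end{proof}

\section{Counting classes for large dimensions}\label{S-large}
We can now prove our main theorem. The remaining step is von Staudt's encoding
of arithmetic by incidences, which also underlies Mn\"ev's universality theorem
and its use in \cite{BB}.

\begin{theorem}\label{T-univ}
For a closed subring $\cR\subseteq\cF$, the following are equivalent.
\begin{enumerate}
\item $\cR$ contains the number $\kappa_{\mu\nu}$ of solutions of every matrix
problem $k[x]_{\mu\times\nu}$.
\item $\cR$ contains the number $\rho_l$ of unipotent classes of every parabolic
subgroup $P^l$.
\item $\cR$ contains every $\cl(P^l)$.
\item $\cR$ contains every $\cl(U^l)$.
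\item $\cR$ contains $|Y(\F_q)|$ for every scheme $Y$ of finite type over $\Z$.
\end{enumerate}
\end{theorem}

\begin{proof}
By the orbit counting lemma, each function in the first four statements is the
number of points of a scheme of commuting pairs, divided by the order of the
group. So the last statement implies the others.

Assume one of the first four. By Propositions~\ref{P-framed}, \ref{P-walks}
and~\ref{P-conf}, $\cR$ contains the number of tuples of points in
$\mathbb P^2(k)$ with any given rank function. So it contains the number of
tuples in which certain triples are required to be collinear and certain others
are required not to be.

By stratifying, we may assume that $Y$ is affine. After introducing variables
for intermediate results, $Y(k)$ is the solution set of a fixed finite system of
equations $a+b=c$ and $ab=c$. Here $a,b,c$ belong to a set of symbols consisting
of the variables together with 0 and 1. Consider points $B,C,D$, and $A_a$,
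$A_{a,b}$ for all symbols $a,b$, subject to these conditions:
\begin{itemize}
\item no three of $A_0,A_1,B,C$ are collinear;
\item $D$ lies on the lines $A_0A_1$ and $BC$;
\item $A_a$ lies on $A_0A_1$ but not on $BC$;
\item $A_{a,b}$ lies on the lines $A_aC$ and $A_bB$.
\end{itemize}
A unique element of $\PGL_3(k)$ takes $A_0$ and $A_1$ to the affine points
$(0,0)$ and $(1,1)$, and $B$ and $C$ to the horizontal and vertical directions.
Then $D$ is the diagonal direction, $A_a=(a,a)$ for an arbitrary value of each
variable $a$, and $A_{a,b}=(a,b)$. The equation $a+b=c$ says that
$A_{0,b},A_{a,c},D$ are collinear. The equation $ab=c$ says that
$A_0,A_{1,b},A_{a,c}$ are collinear. With these conditions added, the number of
configurations is $|\PGL_3(k)|\,|Y(k)|$. So $|Y(k)|\in\cR$.
\end{proof}

\begin{corollary}\label{C-nonpoly}
Let $p$ be any prime. Each of the four families $\kappa_{\mu\nu}$, $\rho_l$,
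$\cl(P^l)$ and $\cl(U^l)$ has a member which is not a polynomial in $q$ as $q$
runs over the powers of $p$. Moreover, there is no modulus for which it is a
polynomial on each residue class of such $q$.
\end{corollary}

\begin{proof}
Let $\cR$ consist of the $f\in\cF$ for which there is an $M\ge1$ such that, for
large $r$ in each residue class modulo $M$, $f(p^r)$ is a rational function of
$p^r$. This is a closed subring. It contains every function which is polynomial
on residue classes of powers of $p$, because $p^r$ is eventually periodic to any
modulus.

Let $Y$ be an elliptic curve over $\F_p$, and put $a_r=p^r+1-|Y(\F_{p^r})|$. If
the point count of $Y$ were in $\cR$, then Hasse's bound $|a_r|\le2p^{r/2}$
would force $a_r$ to be bounded. This contradicts $a_{2r}=a_r^2-2p^r$. So all
five statements of Theorem~\ref{T-univ} fail for $\cR$.
\end{proof}

The statement about $\rho_l$ disproves \cite[Conjecture~1]{Ev}, and the
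statement about $\cl(U^l)$ answers \cite[Question~1.1]{GR}. By
Section~\ref{S-pairs}, the numbers of commuting pairs in the nilradical of a
parabolic subalgebra, and of commuting nilpotent pairs in the subalgebra itself,
are not always polynomials either. So the quiver conjectures of \cite{HeP,Mo}
already fail for linearly oriented quivers of type $A$. The proof is effective,
but the dimensions it produces are very large.

\section{Counting classes for small dimensions}\label{S-small}
We finish by extending the range in which the class number of $P^{(m,n)}$ is
known to be a polynomial. For a finite poset $\Pi$, let $\mathfrak u_\Pi$ be the
algebra of matrices indexed by $\Pi$ whose $(i,j)$-entry is zero unless $i<j$.
The \emph{pattern group} of $\Pi$ is $U_\Pi=1+\mathfrak u_\Pi$. We quote two
results.
\begin{itemize}
\item (Pak and Soffer \cite[Section~1]{PS}, by machine computation.) If $\Pi$
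has at most 9 elements, then $\cl(U_\Pi)$ is a polynomial in $q$.
\item (Evseev \cite[Theorem~1.1]{Ev}.) For a partition $\lambda$ with parts at
most $n$, let $P_\lambda\subseteq\GL_n(k)$ be the stabilizer of a chain of
subspaces of dimensions $\lambda_i$. Then
\begin{equation}\label{E-evseev}
\cl(P^{(m,n)})=\sum_{j=0}^m\cl(\GL_{m-j}(k))
\sum_{|\lambda|=j,\ \lambda_1\le n}\cl(P_\lambda).
\end{equation}
\end{itemize}
The next lemma is a block version of the method of removing a maximal element
used in \cite{Ev,PS}.

\begin{lemma}\label{L-remove}
Let $A$ be a set of maximal elements of $\Pi$ which all have the same set $I$ of
predecessors. Suppose there is a height function on $\Pi$ such that, for
$i\in I$ and $j\in\Pi$, we have $i<j$ exactly when $i$ has smaller height than
$j$. For $T\subseteq I$, let $\Pi_T$ be obtained from $\Pi$ by deleting $A$ and
all relations $i<j$ with $i\in T$ and $j\in I$. Then $\cl(U_\Pi)$ is a
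$\Z[q^{\pm1}]$-linear combination of the $\cl(U_{\Pi_T})$.
\end{lemma}

\begin{proof}
Each $\Pi_T$ is a poset because $I$ is closed downwards. Let $(X,Y)$ be a
commuting pair in $\mathfrak u_{\Pi\setminus A}$, and let $t$ be the codimension
of $Xk^I+Yk^I$ in $k^I$. As in Section~\ref{S-pairs}, the pair has
$q^{|A|(|I|+t)}$ commuting extensions to $\mathfrak u_\Pi$. Now $q^{|A|t}$
counts the $|A|$-tuples of linear forms on $k^I$ which kill $Xk^I+Yk^I$. Sort
these tuples by their span $\Phi$. The number of commuting pairs in
$\mathfrak u_\Pi$ becomes
\[
q^{|A||I|}\sum_\Phi N_\Phi\prod_{i=0}^{\dim\Phi-1}(q^{|A|}-q^i),
\]
where $N_\Phi$ counts the commuting pairs $(X,Y)$ such that $\Phi$ kills
$Xk^I+Yk^I$.

List $I$ in order of height. By the hypothesis, the upper triangular subgroup of
$\GL(k^I)$ normalizes $\mathfrak u_{\Pi\setminus A}$, so $N_\Phi$ is constant on
its orbits. These orbits are Schubert cells. Each has size a fixed power of $q$
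and contains the span of the coordinate forms indexed by some $T\subseteq I$.
For that subspace, $N_\Phi$ is the number of commuting pairs in
$\mathfrak u_{\Pi_T}$.
\end{proof}

\begin{lemma}\label{L-three}
If $|l|\le12$, then $\cl(U^l)\in\Q[q^{\pm1}]$.
\end{lemma}

\begin{proof}
The group $U^l$ is the pattern group of a poset ordered by height, the height of
an index being the number of its block. We apply Lemma~\ref{L-remove} three
times with this height function. If a poset with no relations appears, its group
is trivial and we stop.

First let $A_1$ be the top block, with set of predecessors $I_1$. In a resulting
poset, the predecessors of $j$ are the elements of $I_1\setminus T_1$ of smaller
height than $j$. These sets are nested.

Next let $I_2$ be the largest of these sets, and let $A_2$ consist of all
elements whose set of predecessors is $I_2$. These elements are maximal, and the
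lemma applies.

Every remaining element had as its predecessors a proper initial segment of
$I_2$ by height. So the set $A_3$ of elements of greatest height in $I_2$ now
consists of maximal elements. Their common set of predecessors $I_3$ consists of
the elements of $I_2\setminus T_2$ of smaller height. No relation $i<j$ with
$i\in I_3$ has been deleted between surviving elements, so the lemma applies
again.

The posets now have at most $|l|-3\le9$ elements, and the result of Pak and
Soffer finishes the proof.
\end{proof}

\begin{theorem}\label{T-small}
If $m\le12$ or $n\le12$, then $\cl(P^{(m,n)})$ is given, for all prime powers
$q$, by a polynomial in $\Z[q]$. In particular this holds for every maximal
parabolic subgroup of $\GL_N(q)$ with $N\le25$.
\end{theorem}

\begin{proof}
Since $P^{(m,n)}\cong P^{(n,m)}$, we may assume that $n\le12$. By
Lemma~\ref{L-three}, \eqref{E-e} and \eqref{E-mob}, each $h_l$ with $|l|\le12$
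is a rational function of $q$. By \eqref{E-euler} so is each $\cl(P^l)$ with
$|l|\le12$, and by \eqref{E-evseev} so is $\cl(P^{(m,n)})$. The only
denominators are constants and products of $q$ and the $q^i-1$, so no value of
$q$ is excluded. A rational function over $\Q$ which is integral at infinitely
many integers is a polynomial.

It remains to prove that the coefficients are integers. Put $P=P^{(m,n)}$. The
scheme of commuting pairs in $P$ has $|P|\cl(P)=\sum a_iq^i$ points, so its zeta
function over $\F_p$ is $\prod_i(1-p^it)^{-a_i}$. Zeta functions of varieties
over finite fields are rational \cite{Dw}, so each $a_i$ is an integer. Since
$|P|$ is a monic polynomial in $\Z[q]$, it follows that $\cl(P)\in\Z[q]$.
\end{proof}

\end{document}
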